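\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{microtype,enumerate,array}
\usepackage[margin=1.08in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^3}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ha}{\hat a}
\newcommand{\hq}{\hat q}
\newcommand{\Rot}{\mathsf{O}}

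\title{Global minimality of the hedgehog Skyrmion under pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider degree-one maps from $\R^3$ to $\Sph$ in the Skyrme model with a sextic term of strength $\eps\ge0$, a pion mass $m\ge0$, and an external pressure $P$ acting on the region where the field differs from the vacuum. We prove that the minimum is attained by a hedgehog, uniquely up to translations and rotations, whenever $\eps\ge1$ and $(\eps-1)P^2+3P\ge1$. The same holds in the classical model $\eps=m=0$ for $(3-\sqrt5)/2\le P\le2/3$. The proof calibrates the energy on each level surface of the chiral angle by a weighted Jacobian and an area term. The symmetry conjecture at zero pressure is not settled here. In that case we raise the Skyrme--Faddeev bound for a single Skyrmion from $12\pi^2$ to $14\pi^2$, against a conjectured value of about $14.78\pi^2$. We also show that the hedgehog minimizes the energy for its own boundary values in every centered ball on which its radial pressure is at least $(3-\sqrt5)/2$.
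\end{abstract}

\section{Introduction and main results}\label{sec:intro}

In the Skyrme model a nucleon is a map of degree one from space to the three-sphere that has least energy~\cite{Skyrme1961,MantonSutcliffe2004}. The Dirichlet energy favors collapse, and terms of higher order in the gradient resist it. The minimizer is expected to be a hedgehog, that is, equivariant under all rotations, and the standard computations of nucleon properties start from this assumption~\cite{AdkinsNappiWitten1983}. The same assumption is made for dense matter, where a Skyrmion is compressed into a finite volume~\cite{KutscheraPethickRavenhall1984,AdamHaberichterWereszczynski2015}. In neither setting does the hedgehog saturate the topological energy bound, so that bound cannot identify it as a minimizer.

We prove the symmetry of compressed Skyrmions in two explicit parameter regimes and find all minimizers there. No symmetry, continuity, or injectivity is required of the competitors, and no parameter has to be asymptotically small or large. For the uncompressed Skyrmion our results are partial: minimality in a ball around the center, and a lower bound within about five percent of the hedgehog energy.

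Let $U=(U_0,\dots,U_3):\R^3\to\Sph$, with vacuum $e_0=(1,0,0,0)$. We view $DU$ as a $3\times3$ matrix by choosing an oriented orthonormal frame of $T_U\Sph$. The \emph{chiral angle} of $U$ is $F=\arccos U_0\in[0,\pi]$. For $\eps,m\ge0$ set $V(t)=2m^2(1-\cos t)$ and
\begin{equation}\label{eq:energy}
E(U)=\int_{\R^3}W_U\dd x,\qquad
W_U=|DU|^2+|\cof DU|^2+\eps(\det DU)^2+V(F).
\end{equation}
General coefficients $c_2,c_4>0$ and $c_6\ge0$ in front of the first three terms reduce to this form by scaling, with $\eps=c_2c_6/c_4^2$. The classical Skyrme model is $\eps=m=0$. We work in
\[
\cA=\bigl\{U\in H^1_{\rm loc}(\R^3;\Sph):\ U-e_0\in L^6,\ DU\in L^2,\ \cof DU\in L^2\bigr\}
\]
and allow $E$ to take the value $+\infty$. The degree
\[
Q(U)=\frac1{2\pi^2}\int_{\R^3}\det DU\dd x
\]
is an integer for every $U\in\cA$ by~\cite{EstebanMueller1992}, and we put $\cA_1=\{U\in\cA:Q(U)=1\}$. At pressure $P>0$ the quantity to be minimized is the enthalpy
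\[
E_P(U)=E(U)+P\,|\{U\ne e_0\}|.
\]

The hedgehog with profile $f$ is the map
\begin{equation}\label{eq:hedgehog}
H(x)=\Bigl(\cos f(r),\ \sin f(r)\,\frac xr\Bigr),\qquad r=|x|.
\end{equation}
We orient $\Sph$ so that $\det DH\ge0$ when $f$ decreases. With
\[
y=\frac{\sin^2f}{r^2},\qquad A(y)=1+2y+\eps y^2,
\]
the Euler--Lagrange equation for the profile is
\begin{equation}\label{eq:ode}
\bigl(r^2A(y)f'\bigr)'=2\sin f\cos f\,\bigl((1+\eps y)f'^2+1+y\bigr)+m^2r^2\sin f,
\end{equation}
and the \emph{radial pressure} of a solution is
\begin{equation}\label{eq:T}
T=A(y)f'^2-2y-y^2-V(f).
\end{equation}
Finally, let $P_*=(3-\sqrt5)/2\approx0.382$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $P>0$, and suppose that either
\begin{equation}\label{eq:range-a}
\eps\ge1,\qquad m\ge0,\qquad(\eps-1)P^2+3P\ge1,
\end{equation}
or
\begin{equation}\label{eq:range-b}
\eps=m=0,\qquad P_*\le P\le\tfrac23 .
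\end{equation}
There are a radius $\rho_P>0$ and a solution $f\in C^1([0,\rho_P])$ of~\eqref{eq:ode} with
\[
f(0)=\pi,\qquad f(\rho_P)=0,\qquad f'(\rho_P)=-\sqrt P,\qquad f'<0,
\]
that has the following property. Extend $f$ by zero and let $H_P$ be its hedgehog. Then $E_P$ attains its minimum over $\cA_1$, and the minimizers are exactly the maps $x\mapsto H_P(\Rot(x-x_0))$ with $\Rot\in SO(3)$ and $x_0\in\R^3$.
\end{theorem}

\begin{corollary}\label{coro:volume}
Fix $\eps$ and $m$, and let $P$ vary in the range~\eqref{eq:range-a} or~\eqref{eq:range-b}.
\begin{enumerate}[(i)]
\item The radius $\rho_P$ is continuous and strictly decreasing in $P$. In the range~\eqref{eq:range-a} it tends to zero as $P\to\infty$.
\item If $U\in\cA_1$ and $|\{U\ne e_0\}|\le|B_{\rho_P}|$, then $E(U)\ge E(H_P)$, with equality only for the maps in Theorem~\ref{thm:main}. In particular, $H_P$ is the unique minimizer of $E$, up to rotations, among degree-one maps equal to $e_0$ outside $B_{\rho_P}$.
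\end{enumerate}
\end{corollary}

For $\eps=m=0$, equation~\eqref{eq:ode} has exactly one finite-energy solution $f_{\rm Sk}$ with $f_{\rm Sk}(0)=\pi$ and $f_{\rm Sk}(\infty)=0$; see~\cite{McLeodTroy1991} and also~\cite{Jeong2026}. We write $H_{\rm Sk}$ for its hedgehog, the classical Skyrmion, and $T_{\rm Sk}$ for its radial pressure.

\begin{theorem}\label{thm:zero}
Let $\eps=m=0$.
\begin{enumerate}[(i)]
\item The pressure $T_{\rm Sk}$ decreases strictly to zero. Let $\rho>0$ satisfy $T_{\rm Sk}(\rho)\ge P_*$. If $U\in\cA_1$ agrees with $H_{\rm Sk}$ outside $B_\rho$, then $E(U)\ge E(H_{\rm Sk})$, with equality only for $U=H_{\rm Sk}$.
\item Every $U\in\cA$ of nonzero degree satisfies $E(U)>14\pi^2$.
\end{enumerate}
\end{theorem}

\begin{remarks}
\begin{enumerate}[(1)]
\item Condition~\eqref{eq:range-a} holds for all $P\ge1/3$ once $\eps\ge1$, and its threshold behaves like $\eps^{-1/2}$ for large $\eps$. For these models, Corollary~\ref{coro:volume} solves the degree-one Dirichlet problem in every ball up to the radius that corresponds to the threshold.
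\item We do not prove that $H_{\rm Sk}$ minimizes $E$ over all of $\cA_1$. The pointwise inequality behind our calibration fails in the far field of $H_{\rm Sk}$, where the gradient is small; see Lemma~\ref{lem:support}(ii). The upper endpoint $2/3$ in~\eqref{eq:range-b} is not optimal for the method.
\item Numerically, $E(H_{\rm Sk})\approx1.232\cdot12\pi^2\approx14.78\pi^2$~\cite{MantonSutcliffe2004}. Theorem~\ref{thm:zero}(ii) thus closes about seventy percent of the gap above the topological bound. The numerical slope $-f_{\rm Sk}'(0)\approx2.0075$~\cite{BizonChmajRostworowski2007} gives $T_{\rm Sk}(0)\approx12.2$. A rough integration of~\eqref{eq:ode} indicates that part~(i) applies up to $\rho\approx1.6$, a ball carrying about nine tenths of the degree. None of these approximate values enters a proof.
\end{enumerate}
\end{remarks}

\paragraph{Relation to previous rigorous work}
The bound $E\ge12\pi^2|Q|$ goes back to Skyrme and Faddeev~\cite{Skyrme1961,Faddeev1976}. Existence of a degree-one minimizer in the classical model is due to Esteban~\cite{Esteban1986} and Lin and Yang~\cite{LinYang2004}. It implies that the bound is not sharp, but gives no explicit improvement. Stronger bounds are known when a potential is present~\cite{Harland2014}; they return to $12\pi^2$ as $m\to0$. The hedgehog was constructed in~\cite{KapitanskiLadyzhenskaya1983,McLeodTroy1991}. Its linear stability~\cite{CreekDonningerSchlagSnelson2017} and soliton resolution~\cite{Jeong2026} are known within the equivariant class.

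The minimizers that have been identified without a symmetry assumption saturate a topological bound. This is so for the identity map of a small three-sphere~\cite{Manton1987,Loss1987}, for the purely sextic model with or without pressure~\cite{AdamEtAl2014}, and for the purely quartic model with a special potential~\cite{Harland2014}. To our knowledge, no minimizer had been identified in flat space for an energy~\eqref{eq:energy} that contains the Dirichlet term.

More is known in the plane. Symmetry of chiral magnetic skyrmions was recently proved by Duan~\cite{Duan2026}, Di Fratta, Muratov, Simon and Slastikov~\cite{DiFrattaEtAl2026}, and Li~\cite{Li2026}. From the last two papers we take two techniques: fitting a Jacobian with a target-dependent weight to the energy density along a radial solution, and reducing the sign of the remainder to inequalities for the singular values of that solution. Murakami~\cite{Murakami2026} proved symmetry of the magnetic Ginzburg--Landau vortex by rearranging its modulus. Our use of the coarea formula and the isoperimetric inequality follows the classical proof of the P\'olya--Szeg\H{o} inequality and its equality case~\cite{PolyaSzego1951,BrothersZiemer1988}. Related combinations of Jacobians and isoperimetric estimates identify radial minimizers on spherical shells~\cite{SivaloganathanSpector2010,IwaniecOnninen2012}.

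\paragraph{The calibration argument}
The chiral magnetic energy ties rotations of the target to rotations of the plane. The energy~\eqref{eq:energy} is invariant under both separately, so a sharp lower bound must be attained by every rotated hedgehog. We therefore use only quantities that do not see the rotation. On the level surface $\{F=t\}$ these are the normal derivative $a=|\nabla F|$ and the tangential Jacobian $y=|\det DU|/a$. They control the density through
\[
W_U\ge a^2A(y)+2y+y^2+V(t).
\]
Let $R=R(t)$ be the radius of a ball with the same volume as $\{F>t\}$. We compare $W_U+P$ with
\[
\beta\,|\det DU|+p\,|\nabla F|-\frac{k(t)}{R^2},\qquad \beta,p,k\ge0.
\]
The degree bounds the contribution of the first term from below on each level, and the isoperimetric inequality does the same for the second. After an integration by parts in $t$, the third contributes a term that is linear in $R(t)$.

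The function $R(t)$ belongs to the competitor and is not known in advance. We let $\beta$ and $p$ depend on it and choose
\[
k=r^2(T-P)
\]
along the reference profile. The resulting lower bound on each level is then smallest when $R(t)$ is the radius of the corresponding level sphere of the hedgehog. Stationarity at that radius is the radial equation, and minimality follows from convexity.

It remains to justify the pointwise comparison. Under~\eqref{eq:range-a} it holds for every choice of contact point. In the classical model it holds when the singular values $a=-f'$ and $b=r^{-1}\sin f$ satisfy
\[
-a\le a^2-b^2-1\le a.
\]
These two barriers account for the two endpoints in~\eqref{eq:range-b}.

\paragraph{Outline of the paper}
Section~\ref{sec:pre} contains the pointwise inequalities, and Section~\ref{sec:criterion} integrates them over level surfaces. The radial profiles are constructed in Section~\ref{sec:radial}, and the barriers are verified in Section~\ref{sec:barriers}. Section~\ref{sec:construction} proves Theorem~\ref{thm:main}, Corollary~\ref{coro:volume} and Theorem~\ref{thm:zero}(i). Section~\ref{sec:zero} proves Theorem~\ref{thm:zero}(ii) and does not use the radial equation.

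A prime denotes the derivative of a function of one variable. Along radial profiles a dot denotes $r\,\dif/\dif r$.

\section{Preliminaries}\label{sec:pre}

\subsection{Normal and tangential derivatives}
Let $U\in\cA$. Its chiral angle is the geodesic distance from $U$ to $e_0$, so $F\in H^1_{\rm loc}\cap L^6$. Put $a_U=|\nabla F|$, and put $y_U=|\det DU|/a_U$ where $a_U>0$. At almost every such point $0<F<\pi$. There we choose an orthonormal frame of $\R^3$ starting with $\nabla F/a_U$, and one of $T_U\Sph$ starting with the gradient of the distance to $e_0$. In these frames
\[
DU=\begin{pmatrix}a_U&0\\ \xi&L\end{pmatrix},\qquad \xi\in\R^2,\quad L\in\R^{2\times2},\quad|\det L|=y_U.
\]
We have $|DU|^2=a_U^2+|\xi|^2+|L|^2$ and $|\cof DU|^2\ge y_U^2+a_U^2|L|^2$. Since $|L|^2\ge2y_U$, it follows that
\begin{equation}\label{eq:reduction}
W_U\ge a_U^2A(y_U)+2y_U+y_U^2+V(F).
\end{equation}
Equality holds if and only if $\xi=0$ and $L$ is a multiple of an orthogonal matrix. This is the case for every hedgehog.

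\subsection{Supporting lines}
For $w>0$ and $y\ge0$ define
\begin{equation}\label{eq:G}
G_w(y)=\min_{a>0}\frac{a^2A(y)+2y+y^2+w}{a}=2\sqrt{A(y)\,(w+2y+y^2)}.
\end{equation}
We say that a pair $(\beta,p)$ \emph{supports} $G_w$ if $G_w(y)\ge\beta y+p$ for all $y\ge0$.

Given $\eta>0$, let $\ha$ be the unique minimizer in~\eqref{eq:G} at $y=\eta$. It is determined by
\begin{equation}\label{eq:w}
w=\ha^2A(\eta)-2\eta-\eta^2.
\end{equation}
Then $G_w(\eta)=2\ha A(\eta)$ and $\p_wG_w(\eta)=1/\ha$. The tangent line $\beta y+p$ to $G_w$ at $\eta$ has coefficients
\begin{equation}\label{eq:tangent}
\beta=\frac2{\ha}\bigl((1+\eps\eta)\ha^2+1+\eta\bigr),\qquad
p=\frac2{\ha}(1+\eta)(\ha^2-\eta).
\end{equation}
We call $(\beta,p)$ the \emph{tangent pair} at $\eta$ and set $\hq=\ha^2-\eta-1$.

\begin{lemma}\label{lem:support}
Let $w,\eta>0$.
\begin{enumerate}[(i)]
\item If $(\eps-1)w^2+3w\ge1$, the tangent pair at $\eta$ supports $G_w$, and its line touches $G_w$ only at $\eta$.
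\item Let $\eps=0$. The tangent pair supports $G_w$ if $|\hq|\le\ha$. Its line touches only at $\eta$ if $|\hq|<\ha$.
\item Let $\eps=0$. The pairs
\[
L_\pm(w)=\Bigl(4\sqrt{1\pm\sqrt w}\mp2,\ 2\sqrt w\Bigr)
\]
support $G_w$, where $w<1$ is assumed for $L_-$. The tangent pair equals $L_+(w)$ if $\hq=\ha$. It equals $L_-(w)$, with $w<1$, if $\hq=-\ha$ and $\ha<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $G_w=2\sqrt h$, where $h$ is a polynomial of degree at least three with nonnegative coefficients. The sign of $G_w''$ is that of $2hh''-h'^2$. This expression equals $4((\eps-1)w^2+3w-1)$ at $y=0$, and its derivative $2hh'''$ is positive for $y>0$. Hence $G_w$ is strictly convex on $[0,\infty)$.

(ii) Let $\ha>0$ and $\eta\in\R$ be arbitrary, and define $w,\beta,p$ by~\eqref{eq:w} and~\eqref{eq:tangent} with $\eps=0$. Expansion around $(\ha,\eta)$ gives the identity
\begin{multline}\label{eq:remainder}
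a^2(1+2y)+2y+y^2+w-\beta ay-pa\\
=(1+2y)(a-\ha)^2+\frac{2\hq}{\ha}(a-\ha)(y-\eta)+(y-\eta)^2 .
\end{multline}
For $y\ge0$ the right-hand side is nonnegative if $|\hq|\le\ha$. If $|\hq|<\ha$, it vanishes only at $(\ha,\eta)$.

(iii) For $\eps=0$ we can rewrite~\eqref{eq:w} as
\begin{equation}\label{eq:w-q}
w=(\ha^2-1)^2+\ha^2-\hq^2.
\end{equation}
If $\hq=\pm\ha$, then $w=(\ha^2-1)^2$, $\beta=4\ha\mp2$ and $p=\pm2(\ha^2-1)$. The first claim follows from~\eqref{eq:remainder} with $\ha^2=1\pm\sqrt w$ and $\eta=\ha^2\mp\ha-1$, which need not be positive. The remaining claims follow from the same formulas, since $\hq=\ha$ and $\eta>0$ force $\ha>1$.
\end{proof}

\section{A calibration criterion on level surfaces}\label{sec:criterion}

We begin with the weighted degree identity, which is contained in~\cite{EstebanMueller1992}. Its short proof is included for convenience.

\begin{lemma}\label{lem:degree}
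For $U\in\cA$ and $g\in C(\Sph)$,
\[
\int_{\R^3}g(U)\det DU\dd x=Q(U)\int_{\Sph}g\dd\mathrm{vol}.
\]
\end{lemma}

\begin{proof}
The identity holds for constant $g$, and $\det DU\in L^1$. By uniform approximation we may thus assume that $g$ is smooth with mean zero. Then $g\,\mathrm{vol}=\dif\omega$, where $\omega$ is the restriction of a finite sum of forms $\chi\,\dif u_i\wedge\dif u_j$ with $\chi\in C^\infty(\R^4)$. Accordingly, $g(U)\det DU$ is a finite sum of terms
\[
\nabla(\chi\circ U)\cdot(\nabla U_i\times\nabla U_j).
\]
The field $\nabla U_i\times\nabla U_j$ lies in $L^2$ and is weakly divergence-free. The function $\chi\circ U-\chi(e_0)$ lies in $L^6$ and has gradient in $L^2$, so its gradient is an $L^2$ limit of gradients of test functions. Each term therefore integrates to zero.
\end{proof}

For $0\le t<\pi$ define $R_U(t)$ by $|\{F>t\}|=\frac{4\pi}3R_U(t)^3$. This function is nonincreasing and right-continuous, and it is finite for $t>0$. Let $\Sigma_t$ be the reduced boundary of $\{F>t\}$. We use the coarea formula~\cite{AmbrosioFuscoPallara2000} in the form
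\begin{equation}\label{eq:coarea}
\int_{\R^3}\chi(F)\,h\,a_U\dd x=\int_0^\pi\chi(t)\int_{\Sigma_t}h\dd\cH^2\dd t
\end{equation}
for nonnegative Borel functions $\chi$ and $h$, with Borel representatives of all densities fixed. In particular, $a_U>0$ holds $\cH^2$-almost everywhere on almost every $\Sigma_t$.

\begin{lemma}\label{lem:levels}
Let $U\in\cA$ and $Q(U)\ge1$. Then $R_U>0$ on $(0,\pi)$, and for almost every $t\in(0,\pi)$,
\[
\int_{\Sigma_t}y_U\dd\cH^2\ge4\pi\sin^2t,\qquad
\cH^2(\Sigma_t)\ge4\pi R_U^2,\qquad
\int_{\Sigma_t}\frac{\dif\cH^2}{a_U}\le-4\pi R_U^2R_U'.
\]
Equality in the first inequality implies $\det DU\ge0$ on $\Sigma_t$. Equality in the second implies that $\{F>t\}$ is a ball up to a null set.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:degree} to continuous functions of the distance to $e_0$. This shows that $\{F>t\}$ is not a null set. Together with~\eqref{eq:coarea} it also gives
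\[
\int_{\Sigma_t}\frac{\det DU}{a_U}\dd\cH^2=4\pi Q(U)\sin^2t
\]
for almost every $t$, and the first inequality follows. The second is the isoperimetric inequality. For the third, \eqref{eq:coarea} yields
\[
\int_{t_1}^{t_2}\int_{\Sigma_t}\frac{\dif\cH^2}{a_U}\dd t\le|\{t_1<F\le t_2\}|=\frac{4\pi}3\bigl(R_U(t_1)^3-R_U(t_2)^3\bigr),
\]
and we differentiate.
\end{proof}

The next proposition turns a family of supporting lines into an energy bound.

\begin{proposition}\label{prop:criterion}
Let $0\le t_0<\pi$ and $P\ge0$. Let $\sigma\in L^1(t_0,\pi)$, and let $k\in C^1([t_0,\pi])$ be positive on $(t_0,\pi)$ with $k(\pi)=0$. Suppose that for all $t\in(t_0,\pi)$ and $R>0$ there are $\beta,p\ge0$ such that
\begin{enumerate}[(i)]
\item $(\beta,p)$ supports $G_w$, where $w=P+V(t)+k(t)/R^2$;
\item $\beta\sin^2t+pR^2\ge\sigma(t)+k'(t)R$.
\end{enumerate}
Then every $U\in\cA$ with $Q(U)\ge1$ and $R_U(t_0)<\infty$ satisfies
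\begin{equation}\label{eq:criterion}
\int_{\{F>t_0\}}(W_U+P)\dd x\ge4\pi\int_{t_0}^\pi\sigma\dd t-4\pi k(t_0)R_U(t_0).
\end{equation}
If equality holds and $P>0$, then $a_U>0$ almost everywhere on $\{F>t_0\}$, and all inequalities in~\eqref{eq:chain} below are equalities for almost every $t$.
\end{proposition}

\begin{proof}
For almost every $t$, take $R=R_U(t)$ and the corresponding pair $(\beta,p)$. By~\eqref{eq:reduction}, \eqref{eq:G}, the hypotheses and Lemma~\ref{lem:levels},
\begin{equation}\label{eq:chain}
\begin{split}
\int_{\Sigma_t}\frac{W_U+P+k/R^2}{a_U}\dd\cH^2
&\ge\int_{\Sigma_t}G_w(y_U)\dd\cH^2
\ge\int_{\Sigma_t}(\beta y_U+p)\dd\cH^2\\
&\ge4\pi(\beta\sin^2t+pR^2)\ge4\pi(\sigma+k'R).
\end{split}
\end{equation}
The third inequality of Lemma~\ref{lem:levels} then gives
\[
\int_{\Sigma_t}\frac{W_U+P}{a_U}\dd\cH^2\ge4\pi\bigl(\sigma+(kR_U)'\bigr).
\]
The function $kR_U$ has bounded variation and tends to zero at $\pi$. The singular part of its derivative is nonpositive, so $\int_{t_0}^\pi(kR_U)'\dd t\ge-k(t_0)R_U(t_0)$. Integrating in $t$ and using~\eqref{eq:coarea} proves~\eqref{eq:criterion} with the domain of integration reduced to $\{F>t_0,\ a_U>0\}$. Both assertions follow.
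\end{proof}

\section{The decreasing radial profiles}\label{sec:radial}

The reference maps are obtained by shooting from the center, a method used for the classical Skyrmion in~\cite{McLeodTroy1991}. We stop a trajectory when either the profile or the pressure reaches zero. In this section $\eps,m\ge0$ are arbitrary.

For a solution of~\eqref{eq:ode} write
\[
a=-f',\qquad b=\frac{\sin f}r,\qquad c=\cos f,\qquad y=b^2.
\]
The singular values of $DH$ are $|a|,|b|,|b|$. Equation~\eqref{eq:ode} becomes
\begin{equation}\label{eq:system}
\begin{split}
\dot b&=-(ac+b),\\
A(y)\,\dot a&=-2a(1-\eps y^2)+2bc\bigl((1+\eps y)a^2-1-y\bigr)-m^2r^2b.
\end{split}
\end{equation}
The Lagrangian $\mathcal L=r^2(A(y)f'^2+2y+y^2+V(f))$ has Hamiltonian $r^2T$. The relation $(r^2T)'=-\p_r\mathcal L$ therefore gives the stress balance
\begin{equation}\label{eq:balance}
\dot T=-4(1+y)(a^2-y).
\end{equation}
For $0<f<\pi$ we have $r^2y=(1+c)(1-c)$, and the difference $d=a-b$ satisfies
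\begin{equation}\label{eq:d}
\dot d+\Lambda d=\frac{1+c}{A(y)\,b}\,N,
\end{equation}
where
\[
N=3\eps y^3+2y^2-y-\tfrac12V(f),\qquad
\Lambda=\frac{2(1-\eps y^2)-2bc(1+\eps y)(a+b)}{A(y)}-c .
\]

\subsection{Solutions starting at the center}

\begin{lemma}\label{lem:center}
For each $\alpha>0$ there is a solution $f_\alpha$ of~\eqref{eq:ode} near $r=0$ that is $C^1$ up to the origin and satisfies $f_\alpha(0)=\pi$ and $a(0)=b(0)=\alpha$. The functions $f_\alpha,a,b$ depend continuously on $\alpha$, uniformly on compact parts of the interval of existence, including $r=0$.
\end{lemma}

\begin{proof}
Near the center take $c=-\sqrt{1-r^2b^2}$, so that $1+c$ is $r^2$ times a smooth function of $(r,b)$. At $r=0$ and $d=0$ we have $\Lambda=3$. With $d=rz$, the first equation of~\eqref{eq:system} and~\eqref{eq:d} thus take the form
\[
b'=z+rF_1(r,b,z),\qquad rz'+4z=rF_2(r,b,z),
\]
with $F_1,F_2$ smooth near $(0,\alpha,0)$. For small $\delta$, the right-hand sides of
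\[
b(r)=\alpha+\int_0^r(z+uF_1)\dd u,\qquad z(r)=r^{-4}\int_0^ru^4F_2\dd u
\]
define a contraction on a ball around $(\alpha,0)$ in $C([0,\delta];\R^2)$, locally uniformly in $\alpha$. Its fixed point depends continuously on $\alpha$. The function $f_\alpha=\pi-\arcsin(rb)$ has derivative $-(b+d)$ and solves~\eqref{eq:ode}. For $r\ge\delta$ the equation is regular.
\end{proof}

At the center $T(0)=\eps\alpha^6+\alpha^4-\alpha^2-4m^2$. This polynomial has a single positive root $\alpha_*$ and is positive beyond it. For $\alpha>\alpha_*$ let
\[
\bar r(\alpha)=\sup\{r>0:\ f_\alpha>0\text{ and }T>0\text{ on }(0,r)\}.
\]

\subsection{Monotonicity of the pressure}

\begin{lemma}\label{lem:monotone}
Let $\alpha>\alpha_*$ and $\bar r=\bar r(\alpha)$. On $(0,\bar r)$ we have
\begin{equation}\label{eq:monotone}
a>b>0,\qquad T'<0,\qquad r\tan\frac f2\le\frac2\alpha .
\end{equation}
If $\bar r<\infty$, the solution continues past $\bar r$, and exactly one of the following holds at $\bar r$:
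\begin{itemize}
\item \emph{overshoot:} $f=0$, $f'<0$, and $T=f'^2>0$;
\item \emph{undershoot:} $f>0$, $T=0$, and $T'<0$.
\end{itemize}
\end{lemma}

\begin{proof}
Positivity of $T$ excludes $a=0$, so $a>0$ and $0<f<\pi$. Away from the origin $a$ is bounded as long as $T$ is, by~\eqref{eq:T}. At any point with $a=b>0$ and $T\ge0$, including the center,
\begin{equation}\label{eq:N}
N=T+2\eps y^3+y^2+\tfrac12V(f)>0.
\end{equation}
Near the center we thus have $\dot d+\Lambda d>0$, $\Lambda>0$ and $d\to0$. Multiplication by an integrating factor gives $d>0$ for small $r>0$. At a first positive zero of $d$ with $f>0$ and $T\ge0$, equations~\eqref{eq:d} and~\eqref{eq:N} would give $\dot d>0$, which is impossible. Hence $a>b$, and $T'<0$ by~\eqref{eq:balance}. The logarithm of $r\tan(f/2)$ has dot derivative $1-a/b<0$, and $r\tan(f/2)\to2/\alpha$ at the center. This proves~\eqref{eq:monotone}.

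Since $0<T\le T(0)$, the solution continues past a finite $\bar r$. If $f(\bar r)=0$, then $f'(\bar r)\ne0$ by uniqueness for~\eqref{eq:ode}. Otherwise $T(\bar r)=0$, and the argument above gives $d(\bar r)>0$ and $T'(\bar r)<0$.
\end{proof}

Both kinds of exit are transversal. The overshooting and the undershooting slopes therefore form open sets, on which $\bar r$ is continuous. Moreover, $\bar r$ is lower semicontinuous on $(\alpha_*,\infty)$. For an overshooting slope we define the terminal pressure $\Pi(\alpha)=T(\bar r(\alpha))$, which is also continuous.

\subsection{Small and large slopes}

\begin{proposition}\label{prop:shooting}
\begin{enumerate}[(i)]
\item All large slopes overshoot, with $\bar r(\alpha)\to0$ and $\Pi(\alpha)\to\infty$ as $\alpha\to\infty$.
\item Let $\alpha_0$ be the left endpoint of a connected component of the set of overshooting slopes. Then $\alpha_0>\alpha_*$ and $\bar r(\alpha_0)=\infty$. Along $f_{\alpha_0}$ both $f$ and $T$ tend to zero, and $\Pi(\alpha)\to0$ as $\alpha\downarrow\alpha_0$. If $\eps=m=0$, then $f_{\alpha_0}=f_{\rm Sk}$.
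\end{enumerate}
\end{proposition}

\begin{proof}
(i) Put $K=4m^2+\frac14$. Since $y\le a^2$,
\[
(1+y)(a^2-y)\le T+V(f)+y(1-a^2)\le T+K,\qquad T+K\ge\bigl(y-\tfrac12\bigr)^2.
\]
By~\eqref{eq:balance} and the first inequality, $r^4(T+K)$ is nondecreasing. While $f\ge\pi/2$, \eqref{eq:monotone} gives $r\le2/\alpha$ and
\[
b=\frac{1-c}{r\tan(f/2)}\ge\frac\alpha2 .
\]
For large $\alpha$ the pressure therefore stays positive until $f=\pi/2$. At that point $r^4(T+K)\ge(1-r^2/2)^2\ge\frac12$.

Fix $\delta>0$ with $4\delta^4(K+1)\le1$. From then on $T\ge1/(4r^4)\ge1$ as long as $r\le\delta$, so there is no undershoot in $(0,\delta]$. Suppose that $\bar r>\delta$. On $[\delta/2,\delta]$, \eqref{eq:monotone} gives $f\le8/(\alpha\delta)$. For large $\alpha$ this implies $y\le1$ and $a^2\ge1/(3+\eps)$ there, which is incompatible with the bound on $f$. Hence large slopes overshoot with $\bar r\le\delta$ and $\Pi\ge1/(4\delta^4)$. Since $\delta$ can be arbitrarily small, (i) follows.

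(ii) For $\alpha=\alpha_*$, inequality~\eqref{eq:N} still holds at the center. Thus $d>0$ and $T<0$ for small $r>0$, and slopes slightly above $\alpha_*$ undershoot. It follows that $\alpha_0>\alpha_*$. By openness $\alpha_0$ neither overshoots nor undershoots, so $\bar r(\alpha_0)=\infty$.

By~\eqref{eq:monotone}, $f_{\alpha_0}=O(1/r)$. Hence $y\to0$ and $\liminf a=0$. As $T$ is decreasing and $0<T\le A(y)a^2$, we get $T\to0$. For fixed $r$ and $\alpha$ slightly above $\alpha_0$ we have $\bar r(\alpha)>r$, so $\Pi(\alpha)$ is smaller than the pressure of $f_\alpha$ at $r$. Letting $\alpha\downarrow\alpha_0$ and then $r\to\infty$ gives $\Pi(\alpha)\to0$.

Finally, \eqref{eq:ode} shows that $r^2A(y)a$ decreases once $f<\pi/2$, so $a=O(r^{-2})$. For $\eps=m=0$ the energy is therefore finite, and $f_{\alpha_0}=f_{\rm Sk}$ by uniqueness.
\end{proof}

\section{The two singular-value barriers}\label{sec:barriers}

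Throughout this section $\eps=m=0$, so that $\alpha_*=1$. Along a profile put $q=a^2-y-1$. Comparing~\eqref{eq:T} with~\eqref{eq:w}, we see that the data attached to $w=T$ and $\eta=y$ are $\ha=a$ and $\hq=q$. In view of Lemma~\ref{lem:support}(ii), we want $-a<q<a$. The lower barrier is algebraic.

\begin{lemma}\label{lem:lower}
Let $w>P_*$ and $\eta>0$, and suppose that $\ha^2\ge\eta$. Then $\hq>-\ha$.
\end{lemma}

\begin{proof}
Suppose that $\hq\le-\ha$. Since $\hq\ge-1$, we have $\ha\le1$. Then~\eqref{eq:w} gives $w\le\ha^2$, and~\eqref{eq:w-q} gives $w\le(1-\ha^2)^2$. The smaller of these two numbers is at most $P_*$, the root of $x=(1-x)^2$ in $(0,1)$.
\end{proof}

For the upper barrier we follow the first trajectory that touches it and estimate its terminal pressure.

\begin{proposition}\label{prop:upper}
There is an overshooting slope $\alpha_1$ with $\Pi(\alpha_1)>\frac23$ such that, for every $\alpha\in(1,\alpha_1)$, the solution $f_\alpha$ satisfies $q<a$ on $(0,\bar r(\alpha))$.
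\end{proposition}

\begin{proof}
\emph{The first contact.}
Let $\cV$ be the set of $\alpha>1$ for which $q\ge a$ at some finite $r\le\bar r(\alpha)$. At such a point $a\ge(1+\sqrt5)/2$ and
\[
T=a^2+y(2a^2-2-y)\ge a^2>2.
\]
Since $T$ decreases and $T\le a^2$ whenever $a\le1$, we have $a>1$ up to that point. Thus $r<\pi$ and $\alpha^4-\alpha^2>2$. Continuous dependence, the continuity of $\bar r$ where it is finite, and $q(0)=-1$ now show that $\cV$ is closed. It is nonempty by Proposition~\ref{prop:shooting}(i), because $q=a^2-1$ and $a^2=\Pi$ at an overshoot.

Let $\alpha_1=\min\cV$. Approximating by smaller slopes, we find that $f=f_{\alpha_1}$ satisfies $q\le a$ up to $\bar r$, with equality at some $r_1>0$. If $r_1=\bar r$, then $\alpha_1$ overshoots with $\Pi>2$. Assume from now on that $r_1<\bar r$, so that $q-a$ has an interior maximum at $r_1$.

\smallskip\noindent\emph{Location of the contact.}
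By~\eqref{eq:system},
\[
(1+2y)(\dot q-\dot a)=2(2a-1)(bcq-a)+2(1+2y)(abc+y).
\]
Up to a smooth multiple of $q-a$, the right-hand side equals $2(a^2-1)D$, where
\[
D=2abc+2a^2-4a-1.
\]
At $r_1$ we therefore have $D=0$ and $\dot D\le0$. In the rest of this step all quantities are evaluated at $r_1$. With $u=2abc$,
\[
y=a^2-a-1,\qquad u=1+4a-2a^2=2a-1-2y.
\]
Thus $\dot y=-u-2y=1-2a$, and $\dot q=\dot a$ gives $\dot a=-1$. Using also $\dot c=a(1-c^2)/b$, we obtain
\[
\dot D=5-2u-\frac ua-\frac{u^2}y .
\]
If $a\ge2$, then $y\ge1$ and $-2y<u\le1$. This makes $\dot D$ positive, both for $0\le u\le1$ and for $-2y<u<0$. Hence $\frac32<a<2$ and $b<1$. The inequality $(2a-3)(a-2)\le0$ then reads
\begin{equation}\label{eq:a-lower}
a\ge\frac85+\frac25y\ge\frac{3+y}2 .
\end{equation}
Moreover,
\[
(3+b^2)\Bigl(1-b+\frac34b^2\Bigr)-1-2b^2=(1-b)\Bigl(2-b+\frac14b^2-\frac34b^3\Bigr)\ge0 .
\]
Consequently $bc=1-(1+2y)/(2a)\ge b-\frac34b^2$, that is, $c\ge1-\frac34b>\frac14$.

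The function $\frac12\sin t\,(3-\cos t)-t$ has derivative $\frac12(1-\cos t)(2\cos t-1)$. It vanishes at $0$ and is positive at $\arccos\frac14$, since $11\sqrt{15}/32>1.33>\arccos\frac14$. It is therefore nonnegative in between, and
\begin{equation}\label{eq:angle}
\frac f{2r}=\frac b2\,\frac f{\sin f}\le\frac b2\cdot\frac{3-c}2\le\frac b2+\frac3{16}b^2 .
\end{equation}
Finally, \eqref{eq:w-q} and~\eqref{eq:a-lower} give
\begin{equation}\label{eq:T1}
\sqrt T=a^2-1=a+y\ge\frac85+\frac75b^2 .
\end{equation}

\smallskip\noindent\emph{The pressure after the contact.}
Write $b_1=b(r_1)$ and $f_1=f(r_1)$. Let $I$ be the largest subinterval of $[r_1,\bar r)$ that starts at $r_1$ and on which $T>P_*$. On $I$ we have $c>0$, so $b$ decreases and $y<1$. Then $q\le a$ gives $a<2$, and hence $r\ge r_1+(f_1-f)/2$.

By Lemma~\ref{lem:lower}, $|q|\le a$ on $I$, so the tangent pair at $y$ supports $G_T$. Evaluating at zero gives $p\le G_T(0)=2\sqrt T$. Equations~\eqref{eq:balance} and~\eqref{eq:tangent} say that $\dot T=-2ap$, and therefore $(\sqrt T)'\ge2f'/r$. Integration yields
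\[
\sqrt T\ge\sqrt{T(r_1)}-4\log\Bigl(1+\frac{f_1}{2r_1}\Bigr)\qquad\text{on }I.
\]
We insert~\eqref{eq:angle}, \eqref{eq:T1} and $\log(1+X)\le\log\frac32+\frac23(X-\frac12)$ to get
\[
\sqrt T\ge\frac{44}{15}-4\log\frac32+\frac9{10}b_1^2-\frac43b_1
\ge\frac{44}{15}-4\log\frac32-\frac{40}{81}>0.817>\sqrt{\frac23}.
\]
Thus $I=[r_1,\bar r)$. On this interval $a^2\ge T/3>2/9$, so $\bar r$ is finite. Hence $\alpha_1$ overshoots and $\Pi(\alpha_1)>\frac23$.
\end{proof}

\begin{corollary}\label{coro:profiles}
Let $\alpha_0$ be the left endpoint of the component of overshooting slopes that contains $\alpha_1$. Then $f_{\alpha_0}=f_{\rm Sk}$, and $q<a$ along $f_\alpha$ for all $\alpha\in[\alpha_0,\alpha_1)$. On $(\alpha_0,\alpha_1)$ the function $\Pi$ takes every value in $(0,\frac23]$.
\end{corollary}

\begin{proof}
Combine Propositions~\ref{prop:shooting}(ii) and~\ref{prop:upper} with the continuity of $\Pi$.
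\end{proof}

\section{Construction of the calibration}\label{sec:construction}

We first deal with the unknown volume radius in Proposition~\ref{prop:criterion}. Fix $s,k>0$ and $w_0\ge0$. For $S,R>0$ put
\[
w(R)=w_0+\frac k{R^2},\qquad \Phi(S,R)=S^2G_{w(R)}\Bigl(\frac{s^2}{S^2}\Bigr),\qquad\phi(R)=\Phi(R,R).
\]
Here $4\pi S^2$ stands for the area of a level surface that encloses the volume $\frac{4\pi}3R^3$. Explicitly,
\begin{equation}\label{eq:Phi}
\frac{\Phi(S,R)^2}4=\Bigl(S^2+2s^2+\frac{\eps s^4}{S^2}\Bigr)\Bigl(w_0S^2+\frac{kS^2}{R^2}+2s^2+\frac{s^4}{S^2}\Bigr).
\end{equation}
If $\ha$ and $(\beta,p)$ belong to $w(R)$ and $\eta=s^2/S^2$, then
\begin{equation}\label{eq:Phi-derivatives}
\Phi=\beta s^2+pS^2,\qquad\p_S\Phi=2Sp,\qquad\p_R\Phi=-\frac{2kS^2}{\ha R^3}.
\end{equation}

\begin{lemma}\label{lem:convex}
The function $\phi$ is strictly convex. Let $r>0$ satisfy $\p_S\Phi(r,r)\ge0$, and put $\ell(R)=\phi(r)+\phi'(r)(R-r)$. For every $R>0$ there is a tangent pair $(\beta,p)$ of $G_{w(R)}$ with $p\ge0$ and
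\begin{equation}\label{eq:line}
\beta s^2+pR^2\ge\ell(R),
\end{equation}
where the inequality is strict for $R\ne r$. If $\eps=0$ and this pair does not support $G_{w(R)}$, then it is the tangent pair at $\eta=s^2/R^2$, and $\ha^2\ge\eta$ and $|\hq|>\ha$.
\end{lemma}

\begin{proof}
By~\eqref{eq:Phi}, $\phi$ is the Euclidean norm of a vector with entries $c_jR^j$, where $c_j\ge0$ and $j\in\{-2,\dots,2\}$. These entries are nonnegative and convex, so $\phi$ is convex. Being analytic and unbounded near $0$, it is strictly convex.

We claim that $\Phi(S,R)\ge\ell(R)$ for $S\ge R$, strictly if $R\ne r$. If $\phi'(r)\ge0$, then
\[
\Phi(S,R)\ge\phi(S)\ge\ell(S)\ge\ell(R).
\]
The first inequality is strict for $S>R$, and the second for $S\ne r$. Now let $\phi'(r)<0$. By~\eqref{eq:Phi}, $\log\Phi$ is a convex function of $(\log S,\log R)$, so it lies above its tangent plane at $S=R=r$. This means that
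\[
\Phi(S,R)\ge\phi(r)\Bigl(\frac SR\Bigr)^{\mu}\Bigl(\frac Rr\Bigr)^{\nu},\qquad
\mu=\frac{r\,\p_S\Phi(r,r)}{\phi(r)}\ge0,\quad\nu=\frac{r\phi'(r)}{\phi(r)}<0.
\]
The function $\phi(r)(R/r)^\nu$ is strictly convex and has tangent $\ell$ at $r$, which proves the claim.

Let $S$ minimize $\Phi(\cdot,R)$ on $[R,\infty)$, and take the tangent pair at $\eta=s^2/S^2$. By~\eqref{eq:Phi-derivatives}, $p\ge0$, and $p=0$ unless $S=R$. In both cases $\beta s^2+pR^2=\Phi(S,R)$, and~\eqref{eq:line} follows.

Suppose that $\eps=0$ and $S>R$. Then $\ha^2=\eta$ and $\eta^2-\eta=w(R)>0$. Thus $|\hq|=1<\ha$, and the pair is supporting. The last assertion now follows from~\eqref{eq:tangent} and Lemma~\ref{lem:support}(ii).
\end{proof}

All our minimality statements are cases of the following sharp inequality.

\begin{proposition}\label{prop:sharp}
Let $\alpha>\alpha_*$, let $H$ be the hedgehog of $f=f_\alpha$, and let $0<\rho\le\bar r(\alpha)$ be finite. Put $t_0=f(\rho)$ and $P=T(\rho)$. Assume either~\eqref{eq:range-a}, or that $\eps=m=0$, $P\ge P_*$ and $q<a$ on $(0,\rho)$. Then every $U\in\cA_1$ satisfies
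\begin{equation}\label{eq:sharp}
\int_{\{F>t_0\}}(W_U+P)\dd x\ge\int_{B_\rho}(W_H+P)\dd x.
\end{equation}
If equality holds, there are $x_0\in\R^3$ and $\Rot\in SO(3)$ such that, up to null sets, $\{F>t_0\}=B_\rho(x_0)$ and $U(x)=H(\Rot(x-x_0))$ on this ball.
\end{proposition}

\begin{proof}
Since $P>0$, we may assume that $R_U(t_0)<\infty$.

\smallskip\noindent\emph{The coefficients.}
Let $r(t)$ be the inverse of $f$ on $[t_0,\pi]$, and evaluate $a,y,T$ at $r(t)$. Define
\[
k(t)=r(t)^2\,(T-P).
\]
By Lemma~\ref{lem:monotone}, $k$ is positive on $(t_0,\pi)$, and it vanishes at both endpoints. For fixed $t\in(t_0,\pi)$ we use $\Phi$ and $\phi$ with $s=\sin t$, $k=k(t)$ and $w_0=P+V(t)$. At $S=R=r$ we have $\eta=y$ and $w(r)=T+V(t)$, so $\ha=a$. Let $(\beta_0,p_0)$ be the tangent pair there. Since $a>b$, we have $p_0>0$, and Lemma~\ref{lem:convex} applies.

The stress balance~\eqref{eq:balance} reads $rT'=-2ap_0$. With $r'(t)=-1/a$ and~\eqref{eq:Phi-derivatives} we find
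\[
k'(t)=-\frac1a\bigl(2r(T-P)+r^2T'\bigr)=2rp_0-\frac{2k}{ar}=\phi'(r).
\]
In particular $k\in C^1([t_0,\pi])$. Setting $\sigma(t)=\phi(r)-k'(t)r$, we get $\ell(R)=\sigma(t)+k'(t)R$. On the sphere of radius $r(t)$,
\[
\frac{r^2(W_H+P)}a=\phi(r)-\frac ka=\sigma+(kr)'.
\]
The right-hand side of~\eqref{eq:sharp} therefore equals $4\pi\int_{t_0}^\pi\sigma\dd t$.

\smallskip\noindent\emph{The supporting lines.}
We verify the hypotheses of Proposition~\ref{prop:criterion}, with strict inequality in~(ii) for $R\ne r$. For $R=r$ we take $(\beta_0,p_0)$. By Lemmas~\ref{lem:support} and~\ref{lem:lower}, this pair is supporting and its line touches only at $y$. For $R\ne r$ we take the pair from Lemma~\ref{lem:convex} whenever it is supporting. Under~\eqref{eq:range-a} this is always the case, by Lemma~\ref{lem:support}(i) and $w(R)>P$.

Let $\eps=m=0$, and suppose that the pair is not supporting. Since $w(R)>P_*$, Lemmas~\ref{lem:convex} and~\ref{lem:lower} show that the data attached to $w(R)$ and $s^2/R^2$ satisfy $\hq>\ha$. The opposite strict inequality holds at $r$, so $\hq=\ha$ at some $R_1$ strictly between $r$ and $R$. We use the supporting pair $L_+(w(R))$, for which $\beta s^2+pR^2$ equals
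\[
\phi_+(R)=2\sqrt{PR^4+kR^2}+s^2\Bigl(4\sqrt{1+\sqrt{w(R)}}-2\Bigr).
\]
The first term is convex in $R$. So is the second, because $R^{-2}$ is log-convex, and log-convexity is preserved by sums and positive powers. By Lemma~\ref{lem:support}(iii), $\phi_+\le\phi$ everywhere, with equality at $R_1$. The two functions thus have the same tangent at $R_1$, and
\[
(\phi_+-\ell)(R)\ge(\phi-\ell)(R_1)+(\phi-\ell)'(R_1)\,(R-R_1)>0 .
\]
The last inequality holds because $\phi-\ell$ is strictly convex with minimum zero at $r$. Proposition~\ref{prop:criterion} now gives~\eqref{eq:sharp}.

\smallskip\noindent\emph{The equality case.}
Suppose that equality holds. For almost every $t$, equality in the last step of~\eqref{eq:chain} forces $R_U(t)=r(t)$, so the pair in use is $(\beta_0,p_0)$. Both coefficients are positive. The other equalities in~\eqref{eq:chain} then show that $\{F>t\}$ is a ball of radius $r(t)$ and that, $\cH^2$-almost everywhere on $\Sigma_t$,
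\begin{equation}\label{eq:equality}
a_U=a,\qquad y_U=y,\qquad\det DU>0,\qquad\xi=0,\qquad L^{\mathsf T}L=yI.
\end{equation}
Since $a_U>0$ almost everywhere on $\{F>t_0\}$, the coarea formula shows that~\eqref{eq:equality} holds almost everywhere on this set, with $t=F(x)$.

The function $\varrho=r(\max\{F,t_0\})$ therefore has a $1$-Lipschitz representative. For almost every $\lambda\in(0,\rho)$, the set $\{\varrho<\lambda\}$ is a ball $B_\lambda(x_\lambda)$ up to a null set. If $\lambda<\lambda'$ are two such values, the Lipschitz bound gives $B_{\lambda'}(x_\lambda)\subset\{\varrho<\lambda'\}$, and so $x_\lambda=x_{\lambda'}$. After a translation, $\{F>t_0\}=B_\rho$ and $F(x)=f(|x|)$ there.

On $B_\rho\setminus\{0\}$ write $U=(\cos f,\,n\sin f)$ with a unit vector field $n\in H^1_{\rm loc}$. By~\eqref{eq:equality}, $\p_rn=0$, and $|x|\,Dn$ is an orientation-preserving isometry on the tangent planes of the spheres around the origin. Hence the gradient of $|x|\,n(x)$ lies in $SO(3)$ almost everywhere. An $H^1_{\rm loc}$ map with this property on a connected open set is affine~\cite{Reshetnyak1967}. Thus $n(x)=\Rot x/|x|$ for some $\Rot\in SO(3)$.
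\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Under~\eqref{eq:range-a}, let $J$ be the unbounded component of overshooting slopes. By Proposition~\ref{prop:shooting}, $\Pi(J)=(0,\infty)$. Under~\eqref{eq:range-b}, let $J=(\alpha_0,\alpha_1)$ as in Corollary~\ref{coro:profiles}. In either case there is $\alpha\in J$ with $\Pi(\alpha)=P$.

Put $f=f_\alpha$ and $\rho_P=\bar r(\alpha)$. The map $H_P$ is Lipschitz and has degree one. Proposition~\ref{prop:sharp} applies with $\rho=\rho_P$ and $t_0=0$. Since $W_U=0$ almost everywhere on $\{F=0\}=\{U=e_0\}$, it states that $E_P(U)\ge E_P(H_P)$, with equality only for translated and rotated copies of $H_P$. All these copies have the same degree and enthalpy.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:volume}]
Part~(ii) follows by subtracting the volume terms from $E_P(U)\ge E_P(H_P)$.

For~(i), let $P<P'$. The profiles of $H_P$ and $H_{P'}$ have different boundary slopes, so $E_P(H_P)<E_P(H_{P'})$ and $E_{P'}(H_{P'})<E_{P'}(H_P)$. Adding these inequalities gives $\rho_{P'}<\rho_P$. By uniqueness of minimizers, $\bar r(\alpha)=\rho_{\Pi(\alpha)}$ for every $\alpha\in J$ with $\Pi(\alpha)$ in the admissible range. Choose a subinterval of $J$ that $\Pi$ maps onto $[P,P']$. Continuity of $\bar r$ shows that every radius between $\rho_{P'}$ and $\rho_P$ occurs, so the monotone function $P\mapsto\rho_P$ is continuous. Its limit at infinity follows from Proposition~\ref{prop:shooting}(i).
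\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}(i)]
By Corollary~\ref{coro:profiles}, $f_{\rm Sk}=f_{\alpha_0}$, and $q<a$ along this solution. The behavior of $T_{\rm Sk}$ follows from Lemma~\ref{lem:monotone} and Proposition~\ref{prop:shooting}(ii). Apply Proposition~\ref{prop:sharp} with the given $\rho$. Since $f_{\rm Sk}$ decreases, $\{F>t_0\}\subset B_\rho$, and hence
\[
\int_{B_\rho}(W_U+P)\dd x\ge\int_{\{F>t_0\}}(W_U+P)\dd x\ge\int_{B_\rho}(W_{H_{\rm Sk}}+P)\dd x .
\]
This gives $E(U)\ge E(H_{\rm Sk})$. In case of equality, the inclusion $B_\rho(x_0)\subset B_\rho$ forces $x_0=0$. The traces on $\p B_\rho$ agree and $\sin t_0>0$, so $\Rot=I$.
\end{proof}

\section{The energy bound at zero pressure}\label{sec:zero}

Let $\eps=m=P=0$. In place of a weight built from a solution we use an explicit one. With $s=\sin t$ and $c=\cos t$, set
\[
k(t)=s^2\,\Gamma(c),\qquad\Gamma(c)=\frac{5-2c}3.
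\]
Then
\[
k'(t)=2s\lambda(c),\qquad\lambda(c)=c\,\Gamma+\frac{s^2}3=\frac13+\frac53c-c^2 .
\]
In terms of $\delta=1-c$ we have $\Gamma=1+\frac23\delta$ and $\lambda=1+\frac13\delta-\delta^2$. Since $\sqrt\Gamma\ge1+\frac13\delta-\frac1{18}\delta^2$, it follows that
\begin{equation}\label{eq:lambda}
1\le\Gamma\le\tfrac73,\qquad-\Gamma\le\lambda\le\sqrt\Gamma .
\end{equation}
For $w_0=0$ and $R=sx$, formula~\eqref{eq:Phi} gives $\phi(R)=2s^2\psi_c(x)$, where
\[
\psi_c(x)=\sqrt{(\Gamma+2)x^2+2\Gamma+5+2x^{-2}}.
\]
Let $M(c)=\min_{x>0}\bigl(\psi_c(x)-\lambda(c)x\bigr)$. The minimum is attained by~\eqref{eq:lambda}, and $M$ is continuous.

\begin{lemma}\label{lem:zero-criterion}
Every $U\in\cA$ with $Q(U)\ge1$ satisfies
\[
E(U)\ge8\pi\int_0^\pi M(\cos t)\sin^2t\dd t .
\]
\end{lemma}

\begin{proof}
We verify the hypotheses of Proposition~\ref{prop:criterion} with $\sigma=2s^2M(c)$. Fix $t$. For $R=sx$ and $\eta=x^{-2}$ we have $w(R)=\Gamma\eta$, and~\eqref{eq:w} gives
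\begin{equation}\label{eq:ray}
\ha^2-\eta=\frac{\eta(\Gamma+1-\eta)}{1+2\eta}<1,
\end{equation}
where we used $\Gamma<3$. In particular $\hq<0$. Moreover, $p\ge0$ exactly when $x\ge x_*=(\Gamma+1)^{-1/2}$.

At $x_*$ we have $p=0$ and $\ha=1/x_*$, so~\eqref{eq:Phi-derivatives} gives $\psi_c'(x_*)=-\Gamma\le\lambda$. The minimizer $x_0$ in the definition of $M$ therefore satisfies $x_0\ge x_*$. Lemma~\ref{lem:convex} applies with $r=sx_0$ and $\ell(R)=\sigma+k'R$. It provides the required pair unless $x\ge x_*$ and $\hq<-\ha$.

Consider this remaining case. At $x_*$ we have $\hq=-1>-\ha$, so $\hq=-\ha$ at some $x_1\in(x_*,x)$. There $\hq>-1$ by~\eqref{eq:ray}, and hence $\ha<1$. By Lemma~\ref{lem:support}(iii), $w<1$ for all radii beyond $sx_1$, and at $sx_1$ the tangent pair is $L_-$. We use the supporting pair $L_-(w(R))$, for which
\[
\frac{\beta s^2+pR^2-k'R}{2s^2}=\bigl(\sqrt\Gamma-\lambda\bigr)x+1+2\sqrt{1-\sqrt\Gamma/x}.
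\]
By~\eqref{eq:lambda} the right-hand side increases with $x$. At $x_1$ it equals $\psi_c(x_1)-\lambda x_1\ge M(c)$, as required.

Proposition~\ref{prop:criterion} now applies for every $t_0>0$. Since $F\in L^6$, we have $t_0^6R_U(t_0)^3\to0$ as $t_0\downarrow0$. Thus $k(t_0)R_U(t_0)\to0$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}(ii)]
Replacing $U(x)$ by $U(-x)$ if necessary, we may assume $Q(U)\ge1$. Write $\langle g\rangle=\frac2\pi\int_{-1}^1g(c)\sqrt{1-c^2}\dd c$. By Lemma~\ref{lem:zero-criterion}, $E(U)\ge4\pi^2\langle M\rangle$, so it suffices to prove $\langle M\rangle>\frac72$.

Each row of the following table satisfies, with $\Gamma=\Gamma(c_j)$,
\[
\lambda_j\ge\lambda(c_j)+\frac1{64},\qquad
\frac{u^2}{\Gamma+2}+\frac{v^2}{2\Gamma+5}+\frac{z^2}2\le1,\qquad
M_j\le v+2\sqrt{(u-\lambda_j)z}.
\]
All entries are exact decimal numbers.
\[
\begin{array}{r|r|ccc|c}
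c_j&\lambda_j&u&v&z&M_j\\\hline
-1.00&-2.317&0.57&2.298&0.87&5.467\\
-0.75&-1.463&0.64&2.330&0.80&4.924\\
-0.50&-0.734&0.73&2.324&0.73&4.391\\
-0.25&-0.130&0.83&2.297&0.65&3.876\\
0.00&0.349&0.95&2.230&0.56&3.390\\
0.25&0.704&1.06&2.132&0.47&2.950\\
0.50&0.933&1.16&1.997&0.39&2.592\\
0.75&1.037&1.20&1.883&0.35&2.360\\
1.00&1.016&1.17&1.837&0.35&2.301
\end{array}
\]
By the Cauchy--Schwarz and arithmetic--geometric mean inequalities,
\[
\psi_{c_j}(x)\ge ux+v+\frac zx\ge M_j+\lambda_jx\qquad\text{for all }x>0.
\]
For fixed $x$, the function $\psi_c(x)$ is concave in $c$. Between adjacent nodes, $\lambda$ exceeds its chord by at most $\frac1{64}$. Hence $M$ is bounded below by the piecewise linear interpolant of the values $M_j$. The even part of this interpolant is
\[
3.390+0.092\,|c|+0.222\bigl(|c|-\tfrac14\bigr)_++0.288\bigl(|c|-\tfrac12\bigr)_++0.366\bigl(|c|-\tfrac34\bigr)_+ .
\]
For $0\le\theta\le1$,
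\[
\bigl\langle(|c|-\theta)_+\bigr\rangle=\frac4{3\pi}(1-\theta^2)^{3/2}-\frac{2\theta}\pi\Bigl(\arccos\theta-\theta\sqrt{1-\theta^2}\Bigr).
\]
At $\theta=0,\frac14,\frac12,\frac34$ this exceeds $0.424$, $0.213$, $0.080$ and $0.014$, respectively. Therefore $\langle M\rangle>3.504$, and $E(U)>14\pi^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AdamHaberichterWereszczynski2015}
C.~Adam, M.~Haberichter, and A.~Wereszczy\'nski.
Skyrme models and nuclear matter equation of state.
\emph{Phys. Rev. C}, 92:055807, 2015.

\bibitem{AdamEtAl2014}
C.~Adam, C.~Naya, J.~S\'anchez-Guill\'en, J.~M. Speight, and A.~Wereszczy\'nski.
Thermodynamics of the BPS Skyrme model.
\emph{Phys. Rev. D}, 90:045003, 2014.

\bibitem{AdkinsNappiWitten1983}
G.~S. Adkins, C.~R. Nappi, and E.~Witten.
Static properties of nucleons in the Skyrme model.
\emph{Nucl. Phys. B}, 228:552--566, 1983.

\bibitem{AmbrosioFuscoPallara2000}
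L.~Ambrosio, N.~Fusco, and D.~Pallara.
\emph{Functions of Bounded Variation and Free Discontinuity Problems}.
Oxford University Press, 2000.

\bibitem{BizonChmajRostworowski2007}
P.~Bizo\'n, T.~Chmaj, and A.~Rostworowski.
On asymptotic stability of the Skyrmion.
arXiv:math-ph/0701037, 2007.

\bibitem{BrothersZiemer1988}
J.~E. Brothers and W.~P. Ziemer.
Minimal rearrangements of Sobolev functions.
\emph{J. Reine Angew. Math.}, 384:153--179, 1988.

\bibitem{CreekDonningerSchlagSnelson2017}
M.~Creek, R.~Donninger, W.~Schlag, and S.~Snelson.
Linear stability of the Skyrmion.
\emph{Int. Math. Res. Not.}, 2017(8):2497--2537, 2017.

\bibitem{DiFrattaEtAl2026}
G.~Di~Fratta, C.~B. Muratov, T.~M. Simon, and V.~V. Slastikov.
Uniqueness and radial symmetry of magnetic skyrmions.
arXiv:2611.02141, 2026.

\bibitem{Duan2026}
X.~Duan.
Symmetry and uniqueness of degree $-1$ minimizers of a chiral magnetic energy.
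arXiv:2610.39651, 2026.

\bibitem{Esteban1986}
M.~J. Esteban.
A direct variational approach to Skyrme's model for meson fields.
\emph{Comm. Math. Phys.}, 105:571--591, 1986. Erratum: arXiv:math-ph/0401042.

\bibitem{EstebanMueller1992}
M.~J. Esteban and S.~M\"uller.
Sobolev maps with integer degree and applications to Skyrme's problem.
\emph{Proc. Roy. Soc. London Ser. A}, 436:197--201, 1992.

\bibitem{Faddeev1976}
L.~D. Faddeev.
Some comments on the many-dimensional solitons.
\emph{Lett. Math. Phys.}, 1:289--293, 1976.

\bibitem{Harland2014}
D.~Harland.
Topological energy bounds for the Skyrme and Faddeev models with massive pions.
\emph{Phys. Lett. B}, 728:518--523, 2014.

\bibitem{IwaniecOnninen2012}
T.~Iwaniec and J.~Onninen.
$n$-harmonic mappings between annuli: the art of integrating free Lagrangians.
\emph{Mem. Amer. Math. Soc.}, 218(1023), 2012.

\bibitem{Jeong2026}
U.~Jeong.
Stable soliton resolution for the corotational Skyrme model.
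arXiv:2611.05352, 2026.

\bibitem{KapitanskiLadyzhenskaya1983}
L.~V. Kapitanski and O.~A. Ladyzhenskaya.
On Coleman's principle concerning the stationary points of invariant functionals.
\emph{Zap. Nauchn. Sem. LOMI}, 127:84--102, 1983.

\bibitem{KutscheraPethickRavenhall1984}
M.~Kutschera, C.~J. Pethick, and D.~G. Ravenhall.
Dense matter in the chiral soliton model.
\emph{Phys. Rev. Lett.}, 53:1041--1044, 1984.

\bibitem{Li2026}
X.~Li.
Global minimality and local stability of chiral skyrmions.
arXiv:2611.35580, 2026.

\bibitem{LinYang2004}
F.~Lin and Y.~Yang.
Existence of energy minimizers as stable knotted solitons in the Faddeev model.
\emph{Comm. Math. Phys.}, 249:273--303, 2004.

\bibitem{Loss1987}
M.~Loss.
The Skyrme model on Riemannian manifolds.
\emph{Lett. Math. Phys.}, 14:149--156, 1987.

\bibitem{Manton1987}
N.~S. Manton.
Geometry of Skyrmions.
\emph{Comm. Math. Phys.}, 111:469--478, 1987.

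\bibitem{MantonSutcliffe2004}
N.~Manton and P.~Sutcliffe.
\emph{Topological Solitons}.
Cambridge University Press, 2004.

\bibitem{McLeodTroy1991}
J.~B. McLeod and W.~C. Troy.
The Skyrme model for nucleons under spherical symmetry.
\emph{Proc. Roy. Soc. Edinburgh Sect. A}, 118:271--288, 1991.

\bibitem{Murakami2026}
K.~Murakami.
Uniqueness and axial symmetry of degree-one minimizers for the magnetic Ginzburg--Landau energy.
arXiv:2612.37158, 2026.

\bibitem{PolyaSzego1951}
G.~P\'olya and G.~Szeg\H{o}.
\emph{Isoperimetric Inequalities in Mathematical Physics}.
Princeton University Press, 1951.

\bibitem{Reshetnyak1967}
Yu.~G. Reshetnyak.
Liouville's theorem on conformal mappings for minimal regularity assumptions.
\emph{Siberian Math. J.}, 8:631--634, 1967.

\bibitem{SivaloganathanSpector2010}
J.~Sivaloganathan and S.~J. Spector.
On the symmetry of energy-minimising deformations in nonlinear elasticity II: compressible materials.
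\emph{Arch. Ration. Mech. Anal.}, 196:395--431, 2010.

\bibitem{Skyrme1961}
T.~H.~R. Skyrme.
A non-linear field theory.
\emph{Proc. Roy. Soc. London Ser. A}, 260:127--138, 1961.

\end{thebibliography}
\end{document}
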